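\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\ft}{\mathbf t}
\newcommand{\ww}{\mathbf w}
\newcommand{\mm}{\mathfrak m}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}\par\smallskip}

\title[Self-avoiding walk on the incipient infinite cluster]{Scaling limit for the self-avoiding walk on the incipient infinite cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

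\begin{document}

\begin{abstract}
We prove that, in high dimensions, the uniform $n$-step self-avoiding walk on the incipient infinite cluster of critical percolation concentrates, after diffusive rescaling, on a single path chosen by the cluster, and that this path is a Brownian motion. The number of walks is $\mu^n\exp(\sigma\sqrt n\,M_n)$, where $M_n$ converges in law to the maximum at height one of a tree-indexed Brownian motion.
\end{abstract}

\maketitle

\section{Introduction}

How a long polymer behaves in a porous medium is an old question in statistical physics. The standard model is the uniform self-avoiding walk on a percolation cluster; see \cite{BC} for a survey.

The most debated case is the critical one, where the cluster is a fractal. The end-to-end distance of an $n$-step walk is expected to be of order $n^\nu$, with $\nu=1/2$ above six dimensions. This value is the starting point of the expansion $\nu=1/2+(6-d)/42+\cdots$ of Meir and Harris \cite{MH}. The number $Z_n$ of walks is less well understood, even heuristically. It was long assumed to follow a law $\mu^nn^{\gamma-1}$. Fricke and Janke \cite{FJ} found this at odds with exact enumerations for $d=3$, and proposed that the mean of $\log Z_n$ exceeds $n\log\mu$ by a term of order $n^{1-\zeta}$. They measured $\zeta=0.48(3)$, and found the variance of $\log Z_n$ to be linear in $n$. Their enumerations for $2\le d\le7$ are in \cite{FJ2}.

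Rigorous work has dealt with supercritical clusters \cite{Lac} and random conductances \cite{CS}. We know of no earlier proof of any of these predictions for critical clusters of $\Z^d$. The clusters themselves are well understood in high dimensions, following \cite{HS,KN}. Blanc-Renaudie and Hutchcroft \cite{BRH} recently proved that they converge to the continuum random tree with its Brownian embedding. That paper and \cite{CCHS} contain laws of large numbers for additive quantities along long connections.

Our goal is to determine, for large $d$, both the scaling limit of the walk and the fluctuations of $\log Z_n$.

\subsection{The model}

Consider nearest-neighbour bond percolation on $\Z^d$ with parameter $p'$. Let $\CC$ be the cluster of $0$, and let $\tau_{p'}(x)=\PP_{p'}[0\leftrightarrow x]$ and $\chi(p')=\sum_x\tau_{p'}(x)$. We write $p$ for the critical value and drop the subscript when $p'=p$. The law $\PP_\infty$ of the incipient infinite cluster (IIC) is given, for local functions $F$, by
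\begin{equation}\label{iic}
\EE_\infty[F]=\lim_{p'\uparrow p}\frac1{\chi(p')}\sum_x\EE_{p'}[F;\,0\leftrightarrow x].
\end{equation}
For large $d$ this limit exists and agrees with the other usual constructions \cite{HJ,HHH}.

Let $Z_n$ be the number of $n$-step self-avoiding walks from $0$ in the IIC. Given the cluster, choose one of them, $\gamma$, uniformly, and write $\langle\cdot\rangle_n$ for the average over this choice. Let $\Pi_n$ be the law, given the cluster, of the linearly interpolated path $(n^{-1/2}\gamma_{nt})_{0\le t\le1}$. It is a random probability measure on $C([0,1],\R^d)$.

\subsection{Main result}

Let $M$ be the maximum, over the points of height $1$, of a real Brownian motion indexed by the infinite continuum random tree. This variable is defined in Section \ref{sec:limit}. It is not constant and its mean is positive.

\begin{theorem}\label{main}
There is $d_0$ such that, for every $d\ge d_0$, there are constants $\mu>1$, $\sigma>0$ and $\rho>0$ with the following properties as $n\to\infty$.
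\begin{enumerate}
\item $Z_n^{1/n}\to\mu$, $\PP_\infty$-almost surely.
\item Under $\PP_\infty$ we have the convergence in law
\[
\Bigl(\frac{\log Z_n-n\log\mu}{\sqrt n},\ \Pi_n\Bigr)\longrightarrow\bigl(\sigma M,\ \delta_{\rho\beta}\bigr),
\]
where $\beta$ is a standard Brownian motion in $\R^d$, independent of $M$.
\item We have $\EE_\infty\langle|\gamma_n|^2\rangle_n\sim d\rho^2n$, and
\[
\EE_\infty[\log Z_n]=n\log\mu+(\sigma E[M]+o(1))\sqrt n,\qquad
\operatorname{Var}_\infty(\log Z_n)\sim\sigma^2\operatorname{Var}(M)\,n.
\]
\end{enumerate}
\end{theorem}

Thus $\nu=1/2$ in high dimensions, and the law proposed by Fricke and Janke holds there with $\zeta=1/2$. Averaged over the cluster, the walk converges to Brownian motion. In a typical fixed cluster, all but a vanishing proportion of the walks stay within $o(\sqrt n)$ of one path. The theorem is deduced from two conditions at the end of Section \ref{sec:cond}.

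\begin{remark}
The scaling limit of \cite{BRH} does not decide where the walk goes, because all long branches carry the same entropy to first order. The walk follows the branch with the largest fluctuation. We therefore need a central limit theorem for the entropy, holding simultaneously on all branches. We obtain it from a polynomial mixing estimate, Proposition \ref{swap}, proved by exchanging parts of two independent clusters. No result of \cite{BRH,CCHS} is used.
\end{remark}

\begin{remark}
We compute additive quantities along a stationary bi-infinite sequence of pieces separated by cut edges, and then transfer the result. Ben Arous, Cabezas and Fribergh \cite{BCF} used this scheme for the resistance of a branching random walk. Bi-infinite objects have also been built for percolation \cite{CFHJ,BRH} and for the self-avoiding walk on $\Z^d$ \cite{Mar}. Exchanging parts of two independent copies is a classical way to prove mixing; see \cite{vdB}.
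\end{remark}

We have not computed $d_0$, and the proof does not reach the full predicted range $d>6$.

\subsection{Notations}

A statement with a free exponent $a$ or $q$ means that, for each large integer value of the exponent, the statement holds in all sufficiently high dimensions. Theorem \ref{main} needs finitely many such values. Constants $c,C\in(0,\infty)$ may depend on $d$ and on the exponent. We write $C_r$ if they also depend on a number $r$ of leaves. The required dimension never depends on $r$.

For a measure $m$, we write $|m|$ for its mass and $m(F)$ for an integral. The total variation norm is $\|\cdot\|$. A glossary follows the appendix.

\subsection{Organization of the paper}

Section \ref{sec:limit} describes the limit. Section \ref{sec:cond} attaches a labelled tree to the IIC and reduces the theorem to two conditions on that tree. Section \ref{sec:inf} proves the mixing estimate and builds infinite and bi-infinite sequences of pieces. The two conditions are verified in Sections \ref{sec:H} and \ref{sec:S}. The appendix collects the percolation estimates.

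\section{The Brownian motion indexed by the infinite CRT}\label{sec:limit}

\subsection{Definition}

Normalize It\^o's measure $\mathbf n$ on positive Brownian excursions by $\mathbf n(\max>x)=2/x$. An excursion codes a compact real tree, which we equip with one quarter of the image of Lebesgue measure. Graft such trees on $[0,\infty)$, called the backbone, according to a Poisson process of intensity $dt\otimes\mathbf n$. The result $\mathfrak T$ is Aldous' self-similar continuum random tree (CRT) \cite{Ald}. Its closed balls are compact and its measure has full support. Let $h$ be the distance to the root, and let $\mm$ be the restriction of the measure to $\{h\le3\}$.

Given $\mathfrak T$, let $W=(W^0,\dots,W^d)$ be a continuous standard Brownian motion in $\R^{1+d}$ indexed by $\mathfrak T$, equal to $0$ at the root; see \cite{LG}. For $h(s)\le3$, let
\[
\ww(s)\in\mathcal W:=[0,3]\times C([0,3],\R^{1+d})
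\]
consist of the lifetime $h(s)$ and the path of $W$ along the ancestral line of $s$, kept constant after time $h(s)$. The set $\KK=\{\ww(s):h(s)\le2\}$ is compact.

Let $s_0$ be the backbone point of height $3$. The marginals of $\mathbf n$ \cite[Chapter III]{LG} and Mecke's formula give, for $r\ge0$ and bounded $F$,
\begin{equation}\label{crt}
E\int F(\ww(s_0),\dots,\ww(s_r))\,\mm(ds_1)\cdots\mm(ds_r)
=\sum_{\rm shapes}\int E[F]\,dl_1\cdots dl_{2r}.
\end{equation}
The sum is over the $(2r-1)!!$ planted binary trees with leaves labelled $0,\dots,r$. The edge leading to leaf $0$ is infinite. The other edges have lengths $l_i$, subject to leaves $1,\dots,r$ having height at most $3$. On the right, $F$ is evaluated on a Brownian motion indexed by this tree. In particular $E[|\mm|^r]\le(2r-1)!!\,9^r$, so $|\mm|$ has an exponential moment.

\subsection{The optimal branch}

Set $M=\max\{W^0(s):h(s)=1\}$.

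\begin{lemma}\label{opt}
Almost surely:
\begin{enumerate}
\item every point of height $1$ is a limit of points of height greater than $1$;
\item the maximum $M$ is attained at a unique point $s_*$.
\end{enumerate}
The path $\beta$ of $(W^1,\dots,W^d)$ along the ancestral line of $s_*$ is a standard Brownian motion independent of $M$. Moreover $M$ is not constant and $E[M]>0$.
\end{lemma}

\begin{proof}
An excursion has countably many local maximum values, so for almost every grafting height $t$ the number $1-t$ is not one of them. This gives (1).

Two distinct maximizers would have distinct ancestors $s,s'$ at some rational height below $1$. Given $\mathfrak T$, only countably many such pairs have descendants at height $1$. For each pair, the difference between the maxima above $s$ and above $s'$ is the Gaussian variable $W^0(s)-W^0(s')$ plus an independent variable. It is almost surely nonzero, which gives (2).

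The point $s_*$ depends only on $(\mathfrak T,W^0)$, which gives the claim about $\beta$. Finally, $M$ is at least the value of $W^0$ at the backbone point of height $1$. This value is a standard Gaussian, and the inequality is strict with positive probability.
\end{proof}

\section{Reduction to two conditions}\label{sec:cond}

\subsection{Construction of the tree of blocks}

Let $G$ be a connected subgraph of $\Z^d$ containing $0$.

\begin{definition}
An edge $e$ of $G$ is \emph{clean} if its removal splits $G$ into two components and $e$ is the only edge of $\Z^d$ joining them. The \emph{blocks} of $G$ are the components left after all clean edges are removed.
\end{definition}

The clean edges are the bridges of the subgraph of $\Z^d$ induced by the vertices of $G$, so they depend only on the vertex set. They join the blocks into a tree, rooted at the block $o$ containing $0$. For a node $s$ of this tree, $|s|$ is its number of vertices and $h(s)$ is its height. We write $X(s)$ for the vertex through which $s$ is entered from its parent, with $X(o)=0$. The height $h(x)$ of a vertex is that of its block. We will see that the blocks of the IIC are finite and that their tree has a unique infinite ray, its backbone.

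Fix $z\in(0,1)$ and $\bar\ell\ge1$. If $s'$ is a child of $s$, let $g_{s'}(z)=\sum_\pi z^{|\pi|}$, summed over the self-avoiding paths in $G$ from $X(s)$ to $X(s')$. These paths stay in $s$ until their last step. Define $S(o)=\Lambda(o)=0$ and
\[
S(s')=S(s)+\log g_{s'}(z),\qquad
\Lambda(s')=\Lambda(s)+\frac{zg_{s'}'(z)}{g_{s'}(z)}-\bar\ell .
\]
We call $Y=(S,X,\Lambda)$ the label.

\subsection{Conditions for convergence}

Let
\[
H_N=\max\frac{|Y(s')-Y(s)|}{N^{1/4}(h(s')-h(s))^{1/4}},
\]
where $s$ is a strict ancestor of $s'$ and $h(s')\le4N$.

\begin{definition}[Condition (H)]
For all $N,\lambda\ge1$,
\[
\PP_\infty[H_N>\lambda]\le C\lambda^{-300},\qquad
\PP_\infty\Bigl[\max_{h(s)\le4N}|s|>N^{1/10}\Bigr]\le CN^{-3}.
\]
\end{definition}

Given $\sigma_1,\sigma_2>0$ and a node with $h(s)\le3N$, define $\ww_N(s)\in\mathcal W$ as follows. Its lifetime is $h(s)/N$. Its value at time $j/N$ is $N^{-1/2}(S/\sigma_1,X/\sigma_2)$ evaluated at the ancestor of $s$ of height $j$. It is interpolated linearly and is constant after its lifetime. Let $\KK_N=\{\ww_N(s):h(s)\le2N\}$.

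\begin{definition}[Condition (S)]
Under $\PP_\infty$, $\KK_N$ converges in law to $\KK$ for the Hausdorff distance on compact subsets of $\mathcal W$.
\end{definition}

\begin{proposition}\label{cond}
For large $d$ there are $z\in(0,1)$, $\bar\ell\ge1$ and $\sigma_1,\sigma_2>0$ such that (H) and (S) hold.
\end{proposition}

\subsection{Proof of the main theorem assuming the conditions}

\begin{proof}[Proof of Theorem \ref{main}]
Set $\mu=1/z$, $\sigma=\sigma_1\bar\ell^{-1/2}$ and $\rho=\sigma_2\bar\ell^{-1/2}$. Let $n$ be large, $N=\lfloor n/\bar\ell\rfloor$ and $\Delta=\lceil3n^{0.9}\rceil$. Let $\mathcal G_n$ be the event that $H_n\le n^{0.01}$ and all blocks of height at most $4n$ have size at most $n^{0.1}$. By (H), $\PP_\infty[\mathcal G_n^c]\le Cn^{-3}$.

In Steps 1 and 2 we work on $\mathcal G_n$. Up to height $4n$, labels are then at most $2n^{0.51}$ in norm, and they change by $O(n^{0.49})$ over $2\Delta$ generations.

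\step{Step 1: Most walks climb the tree at constant speed}

A self-avoiding walk cannot cross a clean edge twice, so it visits the blocks of one ancestral line in order. Let $T_j$ be the time at which it enters the block of height $j$. Call the walk \emph{regular} if $|T_j-j\bar\ell|\le n^{0.9}$ for every height $j$ that it reaches. At time $i\le n$, a regular walk is in a block whose height is within $\Delta$ of $iN/n$. Hence a regular $n$-step walk ending in $s$ satisfies $|h(s)-N|\le\Delta$ and
\begin{equation}\label{follow}
\sup_{0\le t\le1}\bigl|n^{-1/2}\gamma_{nt}-\rho\,\ww^{\rm sp}_N(s)(t)\bigr|\le Cn^{-0.01},
\end{equation}
where $\ww^{\rm sp}_N(s)$ denotes the last $d$ coordinates of the path.

Let $\Gamma(s)$ be the set of self-avoiding paths from $0$ to $X(s)$. The formula $P_s(\gamma)=z^{|\gamma|}e^{-S(s)}$ defines a probability on $\Gamma(s)$, under which the crossings of the successive blocks are independent. Their durations lie in $[1,n^{0.1}]$, and the mean of $T_j-j\bar\ell$ is the value of $\Lambda$ at the ancestor of height $j$. By Hoeffding's inequality, for $h(s)\le2n$,
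\begin{equation}\label{hoeff}
P_s(\gamma\text{ is not regular})\le4n\exp(-n^{0.6}/4).
\end{equation}

An $n$-step walk ending in $s$ is an element of $\Gamma(s)$ followed by a path inside $s$. Since $z<1$,
\begin{equation}\label{one}
z^n\,\#\{\text{$n$-step walks ending in }s\}\le(2d)^{n^{0.1}}e^{S(s)}.
\end{equation}
For irregular walks this bound can be multiplied by \eqref{hoeff}. At most $(3n^2)^d$ nodes have height at most $n$. Therefore
\begin{equation}\label{irreg}
z^n\,\#\{\text{irregular $n$-step walks}\}\le\exp(-n^{0.6}/5).
\end{equation}

\step{Step 2: Counting the walks}

Let $h(s)=N+\Delta$. The regular elements of $\Gamma(s)$ have $P_s$-probability at least $1/2$, and their lengths exceed $n$. The first $n$ steps of such a path end in an ancestor $s'$ within $2\Delta$ generations of $s$. The $P_s$-probability of these $n$ steps is at most that of their initial part up to $X(s')$, which is at most $z^{n-n^{0.1}}e^{-S(s')}$. This gives the first inequality in
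\begin{equation}\label{sandwich}
\max_{h(s)=N+\Delta}S(s)-Cn^{0.49}\le\log(z^nZ_n)\le\max_{|h(s)-N|\le\Delta}S(s)+Cn^{0.49}.
\end{equation}
The second follows from \eqref{one} and \eqref{irreg}. In particular $|\log(z^nZ_n)|\le3n^{0.51}$ on $\mathcal G_n$, and part (1) follows from the Borel--Cantelli lemma.

\step{Step 3: Passing to the limit}

By (S) and Skorokhod's theorem, for part (2) it is enough to consider a deterministic sequence of clusters in $\mathcal G_n$ such that $\KK_N$ converges to a realization of $\KK$ satisfying Lemma \ref{opt}.

If $|h(s)-N|\le\Delta$ along a sequence of nodes, the limit points of $\ww_N(s)$ are elements of $\KK$ with lifetime $1$. Conversely, an element of $\KK$ with lifetime greater than $1$ is approximated by nodes which eventually have an ancestor of height $N+\Delta$. By Lemma \ref{opt}(1), both maxima in \eqref{sandwich} are thus $\sigma_1\sqrt N(M+o(1))$. Hence $n^{-1/2}\log(z^nZ_n)\to\sigma M$.

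Fix $\varepsilon>0$. By compactness and Lemma \ref{opt}(2), there is $\eta>0$ such that, for large $n$, every node with $|h(s)-N|\le\Delta$ and $S(s)\ge\sigma_1\sqrt N(M-\eta)$ has $\ww_N(s)$ within $\varepsilon$ of $\ww(s_*)$. By \eqref{one} and \eqref{irreg}, all but a proportion $e^{-c\sqrt n}$ of the walks are regular and end in such a node. Now \eqref{follow} gives $\Pi_n\to\delta_{\rho\beta}$, which proves part (2).

On $\mathcal G_n$, both $|\gamma_n|$ and $|\log(z^nZ_n)|$ are at most $C(H_n+1)\sqrt n$. They are always at most $Cn$. By (H), their squares divided by $n$ are uniformly integrable, so part (3) follows from part (2).
\end{proof}

\section{Infinite and bi-infinite sequences of pieces}\label{sec:inf}

\subsection{Definition}

An \emph{animal} is a finite connected subgraph $G$ of $\Z^d$. Its weight is $w(G)=p^{|E(G)|}(1-p)^{|\partial G|}$, where $\partial G$ is the set of lattice edges that touch $G$ and are not in $G$. If $0\in G$, then $w(G)=\PP[\CC=G]$. When a clean edge splits $G$ into $G_1$ and $G_2$, it is the only edge common to $\partial G_1$ and $\partial G_2$, so
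\begin{equation}\label{factor}
w(G)=\kappa\,w(G_1)w(G_2),\qquad\kappa:=p(1-p)^{-2}.
\end{equation}

A \emph{$j$-piece} $\xi$ is an animal $G\ni0$ together with $j$ directed lattice edges, its \emph{exits}, each starting in the root block of $G$. Its weight is $\kappa^jw(G)$, and its size $|\xi|$ is that of the root block. The $j$-pieces have total weight $(2d\kappa)^j\EE[|o|^j]$.

A \emph{frame} $\ft$ is a finite rooted plane tree. A \emph{decoration} of $\ft$ assigns a $\max(j,1)$-piece to each node with $j$ children, and its weight is the product of the weights of the pieces. We place the pieces in $\Z^d$, starting from the root, by translating the origin of the $i$-th child to the endpoint of the $i$-th exit of its parent. The exit of a leaf is not used.

Two nodes \emph{collide} if their animals share a vertex, or are joined by a lattice edge other than the exit from a parent to its child. A decoration without collisions is \emph{valid}. Let $m_\ft$ be the weight measure restricted to valid decorations. We use two facts throughout.

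\smallskip\noindent\emph{Cutting.}
Choose an animal $G\ni0$, a root-preserving embedding of $\ft$ in its tree of blocks, and a directed lattice edge starting in the block of each leaf of $\ft$. Cutting $G$ at the edges of $\ft$ is a bijection from these data to valid decorations. By \eqref{factor}, the weight of the decoration is $w(G)\kappa^{\#\text{leaves}}$.

\smallskip\noindent\emph{Domination.}
Split $\ft$ into connected parts and ignore collisions between different parts. This bounds $m_\ft$ by the product of the measures of the parts.

\smallskip
When $\ft$ is a line of $k$ nodes, a decoration is called a \emph{word} of length $k$. We then write $m_k$ for $m_\ft$, and $c_k=|m_k|$, with $c_0=1$. The two facts give
\begin{equation}\label{ck}
c_k=2d\kappa\,\EE\,\#\{x\in\CC:h(x)=k-1\}\quad(k\ge1),\qquad c_{k+l}\le c_kc_l.
\end{equation}
Likewise, cutting $\CC$ along the ancestral line of a node $s$ gives a word $U(s)$ of length $h(s)$ and the animal $G(s)$ formed by $s$ and its descendants. We translate $G(s)$ by $-X(s)$. For any sets $\mathcal U$ and $\mathcal A$,
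\begin{equation}\label{many}
\EE\,\#\{s:h(s)=k,\ U(s)\in\mathcal U,\ G(s)\in\mathcal A\}\le m_k(\mathcal U)\,\PP[\CC\in\mathcal A].
\end{equation}

Let $\tau^{(n)}(x)$ be the probability that an open self-avoiding path of length at least $n$ joins $0$ to $x$. The next lemma is proved in the appendix.

\begin{lemma}\label{basic}
The following estimates hold.
\begin{enumerate}
\item $\sup_x(\tau^{(n)}*\tau*\tau)(x)\le C(1+n)^{-a}$.
\item $\EE[|o|^a]<\infty$.
\item $1\le c_k\le C$ for all $k$, and $c_k\le1.05$ for large $k$.
\item $\PP[\CC\text{ has a node of height }k]\le C/k$.
\end{enumerate}
\end{lemma}

A frame is \emph{binary} if each node has at most two children. A \emph{corridor} is a line of successive nodes, each with at most one child. A binary frame with at most $r$ leaves splits into at most $r-1$ branch nodes and at most $2r-1$ maximal corridors, which we call its \emph{segments}. By domination and Lemma \ref{basic}, $|m_\ft|\le C_r$, and the size of any given piece has $a$-th moment at most $C_r$ under $m_\ft$. In the rest of this section, frames are binary with at most $r$ leaves.

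\subsection{Exchanging parts of two clusters}

We first show that grafting part of one cluster on another rarely creates a collision far from the graft.

Let $s_+$ be a child of $s_-$ in $\ft$, and let $s'_+$ be a node of $\ft'$. Given decorations of both frames, replace the subtree rooted at $s_+$ by the subtree rooted at $s'_+$. Let $s$ be a remaining node of $\ft$, at distance $n_1$ from $s_-$. Let $s'$ be a node of the grafted subtree, at distance $n_2$ from $s'_+$.

\begin{lemma}\label{far}
The pairs of decorations for which $s$ and $s'$ collide after the graft have $m_\ft\otimes m_{\ft'}$-measure at most $C_r(1+n_1+n_2)^{-a}$.
\end{lemma}

\begin{proof}
Translate the picture so that the exit of $s_-$ used for the graft is $(0,v)$. The pieces on the path from $s_-$ to $s$ form an animal $G\ni0$ with $n_1$ distinguished clean edges. Those on the path from $s'_+$ to $s'$ form an animal $G'\ni v$ with $n_2$ distinguished clean edges.

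Given $v$, $G$, $G'$ and the distinguished edges, the pieces of the two paths are determined up to their unused exits and the origin of the lowest piece of the first path. These choices occur only at endpoints of the paths and at branch nodes. So there are at most $Q:=\prod(2d|\xi|)^3$ of them, the product being over those nodes. Each choice has weight at most $w(G)w(G')$, because $\kappa<1$.

A collision gives vertices $x$ and $x'$ in the pieces of $s$ and $s'$ with $|x-x'|\le1$. The distinguished edges of $G$ are the first $n_1$ clean edges on any self-avoiding path from $0$ to $x$, so $(G,x)$ determines them. The same holds for $(G',v,x')$. Summing over all other pieces by domination, we obtain
\[
(m_\ft\otimes m_{\ft'})(Q^{-1};\text{ collision})
\le C_r\sum_{|v|=1}\ \sum_{|x-x'|\le1}\tau^{(n_1)}(x)\,\tau^{(n_2)}(x'-v).
\]
By Lemma \ref{basic}(1), this is at most $C_r(1+n_1+n_2)^{-2a}$. Domination and $\EE[|o|^5]<\infty$ give $(m_\ft\otimes m_{\ft'})(Q)\le C_r$. The Cauchy--Schwarz inequality finishes the proof.
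\end{proof}

Now fix a corridor of $L$ nodes in each of $\ft$ and $\ft'$. The \emph{upper part} of a frame consists of the strict descendants of the last node of the corridor. Its \emph{lower part} consists of the other nodes outside the corridor. Either part may be empty. Let $\tilde\ft$ and $\tilde\ft'$ be the frames obtained by exchanging the upper parts.

\begin{proposition}\label{swap}
Consider the joint distribution of the decorations of the two lower parts and the two upper parts. Its versions under $m_\ft\otimes m_{\ft'}$ and under $m_{\tilde\ft}\otimes m_{\tilde\ft'}$ differ by at most $C_rL^{-a}$ in total variation.
\end{proposition}

\begin{proof}
We may assume that $L$ is large. Let $l=\lfloor\sqrt{L/2}\rfloor$, and choose $l$ disjoint windows of $2l$ successive positions, the same in both corridors. In a window the two decorations read $UV$ and $U'V'$, where the four words have length $l$. Call the window \emph{good} if $UV$, $U'V'$, $UV'$ and $U'V$ are all valid.

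For a pair of decorations, valid or not, that has a good window, exchange everything above the midpoint of the lowest good window. This preserves the weight and the decorations of the four parts. It also preserves the set of good windows. It is therefore a bijection onto the pairs for $(\tilde\ft,\tilde\ft')$ that have a good window, and its inverse is given by the same rule. By symmetry, it suffices to bound the weight of the valid pairs that have no good window or have an invalid image.

The pairs of valid words $(UV,U'V')$ that do not form a good window have weight at most
\[
2c_l^2(c_l^2-c_{2l})\le2(1.05)^2\bigl((1.05)^2-1\bigr)<\tfrac12 .
\]
By domination, the valid pairs with no good window have weight at most $C_r2^{-l}$.

If a valid pair has an invalid image, two nodes on opposite sides of the chosen midpoint collide. They are not both in the window, so $n_1+n_2\ge l$ in the notation of Lemma \ref{far}. There are $l$ possible midpoints, and at most $C_rn$ pairs of nodes with $n_1+n_2=n$. Using that lemma with exponent $2a+3$, the weight is at most $C_rl\sum_{n\ge l}n^{-2a-2}\le C_rL^{-a}$.
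\end{proof}

\subsection{Mixing properties}

Suppose that a corridor of $\ft$ consists of a buffer of $L$ nodes, a middle of $k\ge0$ nodes, and another buffer of $L$ nodes. Suppose the same for $\ft'$, with a middle of $k'$ nodes. Applying Proposition \ref{swap} to the lower buffers and then to the upper buffers exchanges the two middles. It changes the distribution outside the buffers by at most $C_rL^{-a}$. We call this a \emph{double exchange}.

\begin{lemma}\label{mix}
There are a stationary law $\QQ$ on bi-infinite words and a law $\QQ^+$ on words indexed by $\{1,2,\dots\}$ with the following properties.
\begin{enumerate}
\item Let $J$ be the decoration of the middle of a corridor as above, and $O$ the decoration outside that corridor. With $\QQ_k$ the law of $k$ successive pieces,
\[
\bigl\|m_\ft((J,O)\in\cdot)-\QQ_k\otimes m_\ft(O\in\cdot)\bigr\|\le C_rL^{-a}.
\]
\item In a word of length $n\ge k+L$, let $J$ be the first $k$ pieces and $O$ the pieces after position $k+L$. With $\QQ_k^+$ the law of the first $k$ pieces,
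\[
\bigl\|m_n((J,O)\in\cdot)-\QQ^+_k\otimes m_n(O\in\cdot)\bigr\|\le CL^{-a}.
\]
\item $\QQ$ is invariant under the lattice symmetries fixing $0$, and its strong mixing coefficients satisfy $\alpha(L)\le CL^{-a}$. Under $\QQ$ or $\QQ^+$, the law of any $k$ successive pieces is at most $Cm_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu_{i,j}$ be the law of the pieces in positions $i+1,\dots,i+k$ under $m_{i+k+j}/c_{i+k+j}$. For $i,j\ge L$, a double exchange between $\ft$ and this word gives the bound in (1) with $\nu_{i,j}$ in place of $\QQ_k$. Taking $\ft$ to be a line shows that $\nu_{i,j}$ is Cauchy in total variation as $i,j\to\infty$. The limits are consistent and define a stationary law $\QQ$ satisfying (1). The same argument with one exchange proves (2).

For the mixing bound, take $\ft$ to be a line in (1) and send both its ends to infinity. The symmetry is inherited from $m_n$. The last claim follows from $\nu_{i,j}\le c_ic_jm_k$.
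\end{proof}

\begin{lemma}\label{vertex}
There are $A\ge1$ and $b>0$ such that $c_k\to A$, and $|m_\ft|\to Ab^j$ when $\ft$ has $j$ branch nodes and the lengths of all its $2j+1$ segments tend to infinity.
\end{lemma}

\begin{proof}
Let $\ft$ have a corridor of length $2L$, and let $\ft_k$ be obtained by inserting $k$ nodes in it. A double exchange with a word of length $2L+k$ gives
\[
|m_\ft|\,c_{2L+k}=|m_{\ft_k}|\,c_{2L}+O(L^{-a}),
\]
uniformly in $k$. For lines this says that $\log(c_{n+k}/c_n)=\log(c_{2L+k}/c_{2L})+O(L^{-a})$ for all $n\ge2L$. Average over $n=2L,2L+k,2L+2k,\dots$. Since $\log c_n$ is bounded, we get $\log(c_{2L+k}/c_{2L})=O(L^{-a})$. Thus $c_k$ converges, and $|m_{\ft_k}|=|m_\ft|+O(L^{-a})$.

It follows that $|m_\ft|$ converges for each shape. Call the limit $Ab$ when there is one branch node. An exchange with a word, inside a segment joining two branch nodes, splits a shape into two smaller ones. The product of their limits is $A$ times the original limit. By induction the limit is $Ab^j$.

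To see that $b>0$, let $V$ be the sum of $2d\kappa|s|$ over the nodes of $\CC$ with $N\le h(s)<2N$. Then $\EE[V]\ge N$. In $\EE[V^2]$, pairs of nodes on one ancestral line contribute $O(N^2)$. The other pairs correspond to at most $(2N)^3$ frames with one branch node. So $\EE[V^2]\le(8b+o(1))N^3$. By Cauchy--Schwarz and Lemma \ref{basic}(4), $N^2\le\EE[V^2]\,C/N$, which forces $b>0$.
\end{proof}

\subsection{Representation of the IIC}

\begin{lemma}\label{rep}
The graph obtained by joining the pieces of a word with law $\QQ^+$ has the law of the IIC.
\end{lemma}

\begin{proof}
Let $F$ be a function of the intrinsic ball of radius $n$ about $0$, with mean zero under $\QQ^+$. It is a local function, and it is determined by the first $n+1$ pieces. We show that the limit in \eqref{iic} is zero.

Obtain percolation with parameter $tp$ by keeping each critical open edge with probability $t$. Given the thinned configuration, each closed edge was open with probability at most $1-t$. So evaluating $F$ before thinning changes the ratio in \eqref{iic} by $O(1-t)$.

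For a $1$-piece $\xi$ with exit $(u,v)$, let $\psi(\xi)$ be $t$ times the probability that $0$ and $u$ remain connected after thinning. Then $t^{|\xi|}\le\psi(\xi)\le t$. By cutting, the sum in \eqref{iic} becomes
\[
(2d\kappa t)^{-1}\sum_{k\ge1}m_k\Bigl(F\prod_{i\le k}\psi(\xi_i)\Bigr).
\]
Fix $L$ and put $j=n+1+L$. The terms with $k\le j$ are bounded. For $k>j$, removing the first $j$ factors $\psi$ changes the $k$-th term by at most $Cj(1-t)t^{k-j}$. By Lemma \ref{mix}(2), what remains is at most $CL^{-a}t^{k-j}$ in absolute value. The whole sum is therefore at most $Cj+CL^{-a}/(1-t)$ in absolute value. Since $\chi(tp)\ge c/(1-t)$ by \eqref{chi}, we conclude by letting $t\uparrow1$ and then $L\to\infty$.
\end{proof}

The root blocks of the pieces form the backbone. If $s$ is a child of a backbone node and is not on the backbone, we call $G(s)$ a \emph{bush}. Each piece has law at most $Cm_1$, and cutting a bush from it leaves a $2$-piece. Hence, for any set $\mathcal A$ of animals,
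\begin{equation}\label{bush}
\EE_\infty\,\#\{\text{bushes in $\mathcal A$ attached at height at most }4N\}\le CN\,\PP[\CC\in\mathcal A].
\end{equation}

\section{Estimates on the labels, verifying condition (H)}\label{sec:H}

\subsection{Choice of the constants}

For a $1$-piece $\xi=(G,(u,v))$, let $g_\xi(z)=\sum_\pi z^{|\pi|+1}$, summed over the self-avoiding paths from $0$ to $u$ in $G$. For $0<z\le1$ we have $z^{|\xi|}\le g_\xi(z)\le z(2d)^{|\xi|}$. The \emph{outline} of $\xi$ is its vertex set together with its exit.

\begin{lemma}\label{nondeg}
Under $\QQ_k$, the pieces are independent given their outlines, and the law of each depends only on its own outline. With positive probability, the outline of a piece is such that $g_\xi(z)$ is conditionally non-constant for every $z>0$.
\end{lemma}

\begin{proof}
Clean edges and collisions depend only on outlines. So under $m_n$, given the outlines, the animals are independent. Each is a connected spanning subgraph $G$ of the induced graph, chosen with probability proportional to $w(G)$. This description passes to the limit $\QQ_k$.

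If $u\ne0$, the induced graph contains at least two paths from $0$ to $u$, because no bridge separates them. A spanning tree contains only one of these. It remains to prove that $\QQ[u\ne0]>0$.

Consider pairs $(x,e)$ such that $h(x)<K$ and the edge $e$ lies on an open self-avoiding path from $0$ to $x$. Their expected number is at least $cK^2$, by \eqref{ck} and $c_k\ge1$. For fixed $(x,e)$ the event is increasing, since $h(x)$ counts the edges separating $0$ from $x$ in the induced graph. By Harris' inequality, we lose at most a factor $p^3$ by also requiring the other three edges of a fixed unit square through $e$ to be open. Then $e$ is not clean, so it lies in a block whose first and last vertices on the path differ. This gives
\[
cK^2\le\sum_{k\le K}\sum_{i\le k}m_k(|\xi_i|;\,u_i\ne0).
\]
If $\QQ[u\ne0]=0$, then Lemma \ref{mix}(1) and Cauchy--Schwarz bound the summand by $C\min(i,k-i+1)^{-2}$. The sum is then $O(K)$, a contradiction.
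\end{proof}

The function $z\mapsto\QQ(\log g_\xi(z))$ is continuous and strictly increasing on $(0,1]$, and tends to $-\infty$ at $0$. It is positive at $1$, since $g_\xi(1)\ge1$ is not constant. Let $z\in(0,1)$ be its zero, and set
\[
\ell(\xi)=\frac{zg_\xi'(z)}{g_\xi(z)}\in[1,|\xi|],\qquad\bar\ell=\QQ(\ell),\qquad
y(\xi)=\bigl(\log g_\xi(z),\ v,\ \ell(\xi)-\bar\ell\bigr).
\]
Then $|y(\xi)|\le C|\xi|$, and $y$ is centred under $\QQ$; for $v$ this follows from symmetry. Also, $y$ depends only on the root block and the exit, and $Y(s)$ is the sum of $y$ along the ancestral line of $s$. For a word we write $Y_k=(S_k,X_k,\Lambda_k)=y(\xi_1)+\dots+y(\xi_k)$.

\subsection{Estimates along one line}

\begin{lemma}\label{clt}
We have $m_k(|Y_k|^q)\le Ck^{q/2}$. There are $\sigma_1,\sigma_2>0$ such that, under $\QQ$, the process $N^{-1/2}(S_{\lfloor Nt\rfloor}/\sigma_1,X_{\lfloor Nt\rfloor}/\sigma_2)$ converges in law to a standard Brownian motion in $\R^{1+d}$.
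\end{lemma}

\begin{proof}
We use three classical facts about a centred stationary real sequence with a finite moment of order $2q$ and $\alpha(L)=O(L^{-2q})$, where $q\ge4$.
\begin{itemize}
\item Its $k$-th partial sum has $q$-th absolute moment $O(k^{q/2})$ \cite{Yok}.
\item Its covariances are $O(\alpha(L)^{1/2})$ \cite[Chapter 1]{Rio}, so the variance of that sum is $\varsigma^2k+O(1)$ for some $\varsigma\ge0$.
\item If $\varsigma>0$, the invariance principle holds \cite{OY}.
\end{itemize}
They apply by Lemma \ref{mix}(3). The invariance principle extends to vectors by the Cram\'er--Wold device, since mixing makes increments over disjoint intervals asymptotically independent. By lattice symmetry, the limiting covariance of $(S_k,X_k)/\sqrt k$ is diagonal, with entries $\sigma_1^2,\sigma_2^2,\dots,\sigma_2^2$.

Conditioning on the outlines and using Lemma \ref{nondeg} gives $\operatorname{Var}(S_k)\ge ck$, so $\sigma_1>0$. If $\sigma_2=0$, then $X_k$ is bounded in $L^2$, so $\QQ[|X_k|\le R]\ge1/2$ for some $R$ and all $k$. This is impossible, because
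\[
\sum_{k\ge1}\QQ[|X_k|\le R]\le C\sum_{k\ge1}m_k(|X_k|\le R)\le C\sum_{|x|\le R+1}\tau(x)<\infty .
\]

Under $m_k$, the first and last $L=\lfloor\sqrt k\rfloor$ terms of $Y_k$ contribute at most $CL^q$ to the $q$-th moment. The sum of the other terms has $2q$-th moment $O(k^{2q})$ under both $m_k$ and $\QQ$. By Lemma \ref{mix}(1) with $a=2q$ and Cauchy--Schwarz, its $q$-th moments under $m_k$ and $c_k\QQ$ differ by at most $Ck^qL^{-q}\le Ck^{q/2}$.
\end{proof}

\subsection{Proof of condition (H)}

\begin{proof}
By \eqref{many}, \eqref{bush} and Lemma \ref{mix}(3), the expected number of blocks of height at most $4N$ and size greater than $x$ is at most $CN^2x^{-a}$. This proves the second bound in (H).

Take $q=300$. An ancestral path consists of a part on the backbone, one step into a bush, and a part in that bush, any of which may be absent. The step into a bush is handled by the bound just proved, with $x=\lambda N^{1/4}$.

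Consider a path in a bush, from depth $i$ to depth $j$. Among the dyadic intervals $I\subset[i,j]$, keep those for which $|I|=1$ or $\max I+|I|\le j$. The maximal ones partition $[i,j]$. At most four of them have a given length $k$, since each starts less than $k$ from $i$ or ends less than $3k$ from $j$. If the label changes by at most $\lambda(Nk)^{1/4}$ over each interval of length $k$, it changes by at most $C\lambda(N(j-i))^{1/4}$ over the path.

By Lemma \ref{clt},
\[
m_k\bigl(|Y_k|>\lambda(Nk)^{1/4}\bigr)\le C\lambda^{-q}(k/N)^{q/4}.
\]
When $k>1$, the top node of a kept interval has a descendant $k$ generations later. By \eqref{bush}, \eqref{many}, domination and Lemma \ref{basic}(4), the probability that the required bound fails in some bush is at most
\[
CN\sum_{k\le4N\text{ dyadic}}\frac Nk\cdot\lambda^{-q}\Bigl(\frac kN\Bigr)^{q/4}\cdot\frac1k\le C\lambda^{-q}.
\]
On the backbone we use the same decomposition and Lemma \ref{mix}(3). The factors $N$ and $1/k$ are then absent, and the bound is again $C\lambda^{-q}$.
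\end{proof}

\section{Geometric estimates, verifying condition (S)}\label{sec:S}

We use the method of moments for sampled subtrees, as in \cite{FS,BRH}, together with a lower bound on mass. Let $\mm_N$ give mass $2d\kappa|s|/(bN^2)$ to each node $s$ such that $h(s)\le3N$ and all ancestors of $s$, including $s$, have size at most $N^{1/10}$. By (H), the size restriction removes no node, with probability tending to $1$.

Let $s_0$ be the backbone node of height $3N$. Given the cluster, sample $s_1,s_2,\dots$ independently from $\mm_N/|\mm_N|$, taking $s_i=o$ if $\mm_N=0$. On $\mathfrak T$, sample in the same way from $\mm/|\mm|$.

\begin{lemma}\label{sample}
The masses $|\mm_N|$ converge in law to $|\mm|$. For every $r$, $(\ww_N(s_i))_{0\le i\le r}$ converges in law to $(\ww(s_i))_{0\le i\le r}$.
\end{lemma}

\begin{lemma}\label{thin}
Let $V_k$ be the number of vertices of height at most $k$. For $k\ge6$ and $\theta>0$,
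\[
\PP[\CC\text{ has a node of height $k$, and }V_k\le\theta k^2]\le C\theta/k .
\]
\end{lemma}

\subsection{Proof of condition (S) assuming the two lemmas}

\begin{proof}
Let $\KK_N^r\subset\KK_N$ and $\KK^r\subset\KK$ be the subsets coming from ancestors of $s_0,\dots,s_r$. Lemma \ref{sample} gives $\KK_N^r\to\KK^r$ in law. Since the measure on $\mathfrak T$ has full support, $\KK^r\to\KK$ almost surely. It remains to show that $\KK^r_N$ is close to $\KK_N$ in probability when $N\to\infty$ and then $r\to\infty$.

Fix $\varepsilon\in(0,1)$ and let $k=\lfloor\varepsilon N\rfloor$. Call a node of a bush a \emph{checkpoint} if its height is at most $2N$, its depth in the bush is a multiple of $k$, and it has a descendant $k$ generations later. Every node of height at most $2N$ has an ancestor within $2k$ generations that is a checkpoint or is on the backbone.

By \eqref{bush}, \eqref{many} and Lemma \ref{basic}(4), the expected number of checkpoints is at most $C\varepsilon^{-2}$. By Lemma \ref{thin}, the expected number of checkpoints $s$ with $V_k(G(s))\le\theta k^2$ is at most $C\theta\varepsilon^{-2}$. Also, $|\mm_N|$ is tight. So, outside an event of arbitrarily small probability, there are boundedly many checkpoints, and the descendants of each carry a fraction of $\mm_N$ that is bounded below.

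Hence every checkpoint is an ancestor of one of $s_1,\dots,s_r$, with probability tending to $1$ as $N\to\infty$ and then $r\to\infty$. On that event the Hausdorff distance between $\KK_N^r$ and $\KK_N$ is at most $2\varepsilon+CH_N\varepsilon^{1/4}$. Since $H_N$ is tight and $\varepsilon$ is arbitrary, (S) follows.
\end{proof}

\subsection{Proof of the two lemmas}

\begin{proof}[Proof of Lemma \ref{sample}]
Let $F$ be bounded and Lipschitz on $\mathcal W^{r+1}$. We first prove that
\begin{equation}\label{mom}
\EE_\infty\int F(\ww_N(s_0),\dots,\ww_N(s_r))\,\mm_N(ds_1)\cdots\mm_N(ds_r)
\end{equation}
converges to \eqref{crt}.

For fixed $N$ the integral is a bounded function of the first $3N+1$ pieces. By Lemmas \ref{mix}(2) and \ref{rep}, we may compute its mean under $m_K/c_K$ and let $K\to\infty$. The estimates below are uniform in $K\ge4N$. The line of $K$ nodes and the marked nodes $s_1,\dots,s_r$ span a tree with labelled marks. We fix a plane order for each such marked tree, and sum over them using the cutting bijection.

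\step{Step 1: Degenerate trees}

Call a node \emph{special} if it is marked or has at least two children. Such a node has height at most $3N$ and size at most $N^{1/10}$. Apply domination, cutting at the special nodes. Each remaining corridor contributes at most $C$. Before normalization by $(bN^2)^r$, a special node with $i$ marks and $j$ children contributes at most
\[
C_r\,\EE\bigl[|o|^{i+j};\,|o|\le N^{1/10}\bigr]\le C_rN^{(i+j-2)_+/10}.
\]

The sum of $i+j-1$ over the special nodes equals $r$. Let $e$ be the sum of $(i+j-2)_+$, and let $r_0\le r$ be the number of leaves with exactly one mark. Then there are $r_0+r-e$ special nodes, so there are at most $C_rN^{r_0+r-e}$ marked trees with these values. Their total contribution is at most $C_rN^{r_0+r-9e/10}$.

This is $o(N^{2r})$ unless $r_0=r$ and $e=0$. In that case the frame $\ft$ is binary, with $r$ branch nodes and the marks at distinct leaves. The factors $2d\kappa|s_i|$ are exactly the sums over the exits of those leaves, so the relevant measure is $m_\ft$.

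\step{Step 2: Binary trees}

Put $L=\lfloor N^{1/4}\rfloor$. Only $o(N^{2r})$ binary frames fail to have $2r+1$ segments of length at least $2L$, and we discard them. For the others, $|m_\ft|/c_K=b^r+o(1)$ by Lemma \ref{vertex}. The decorations with a piece of size greater than $N^{1/10}$ at height at most $3N$ have weight $o(1)$. Outside this set, the first and last $L$ pieces of each segment change the labels by $o(\sqrt N)$.

Apply Lemma \ref{mix}(1) to each segment in turn. Up to an error $o(1)$ in total variation, the middles of the segments are independent words with law $\QQ$. By Lemma \ref{clt}, the contribution of $\ft$ to \eqref{mom} is therefore $N^{-2r}(E[F]+o(1))$, uniformly in $\ft$. Here $F$ is evaluated on a Brownian motion indexed by $\ft$ with edges of length $1/N$. These contributions form a Riemann sum for \eqref{crt}.

\step{Step 3: Removing the bias by the mass}

Take $F\ge0$, and consider the finite measure on $[0,\infty)$ given by
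\[
I\mapsto\EE_\infty\Bigl[\int F\,d\mm_N^{\otimes r};\ |\mm_N|\in I\Bigr].
\]
Its $j$-th moment is \eqref{mom} with $r+j$ marks. So its moments converge to those of the analogous measure for $\mathfrak T$. That measure has an exponential moment, and hence the measures converge weakly. The case $r=0$, $F=1$ gives $|\mm_N|\to|\mm|$ in law. For general $F$, integrate the function $x\mapsto\max(x,\eta)^{-r}$ and let $\eta\downarrow0$. Since $|\mm|>0$ almost surely, this gives the second claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thin}]
On the event in question, for each integer $j\in[k/3,2k/3]$ there is a node $s$ of height $j$ with descendants at least $k/3$ generations later. Removing $G(s)$ leaves an animal that still has $V_k\le\theta k^2$. By \eqref{many} and Lemma \ref{basic}(4), the probability is at most
\[
\frac C{k^2}\sum_{j\in[k/3,2k/3]}m_j(V_k\le\theta k^2).
\]
By cutting, the sum equals
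\[
2d\kappa\,\EE\bigl[\#\{x:h(x)+1\in[k/3,2k/3]\};\ V_k\le\theta k^2\bigr].
\]
On this event the count is at most $\theta k^2$, and it vanishes unless $\CC$ has height at least $k/3-1$. By Lemma \ref{basic}(4), the sum is at most $C\theta k$.
\end{proof}

This completes the proof of Proposition \ref{cond}.

\appendix
\section{Basic estimates on critical percolation}

The goal of this appendix is to prove Lemma \ref{basic}. We use the van den Berg--Kesten (BK) inequality freely. Let $\operatorname{dist}$ be the graph distance in $\CC$, and let $B(n)=\{x:\operatorname{dist}(0,x)\le n\}$.

\subsection{Known results}

Let $D(x)=\mathbf 1\{|x|=1\}/(2d)$. For large $d$ we have $1<2dp=1+O(1/d)$ \cite{HS}. We also have, uniformly in $p'<p$ and $k\in[-\pi,\pi]^d$,
\begin{equation}\label{ir}
\hat\tau_{p'}(k)=\frac{1+O(1/d)}{\chi(p')^{-1}+2dp'(1-\hat D(k))};
\end{equation}
see \cite[Theorem 1.1]{HHS}. By Fourier inversion and monotone convergence, $\tau^{*j}$ is bounded when $d>2j$.

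Let $\int$ denote the normalized integral over $[-\pi,\pi]^d$. Then $\int\hat D^2=1/(2d)$ and $\int\hat D^6=O(d^{-3})$. By Jensen's inequality, $\int(1-\hat D)^{-8}$ is nonincreasing in $d$, and it is finite for $d\ge17$. Use \eqref{ir}, the bound $|(1-x)^{-4}-1|\le15|x|(1-x)^{-4}$ on $[-1,1)$, and Cauchy--Schwarz. As $d\to\infty$, we get
\begin{equation}\label{small}
\nabla_d:=(D*\tau^{*3})(0)\to0,\qquad
\eta_d:=2dp\,\bigl[2d\,(D*D*\tau^{*4})(0)-1\bigr]\to0.
\end{equation}

The Aizenman--Newman inequalities state that $2d(1-\nabla_d)\chi^2\le\chi'\le2d\chi^2$ below $p$; see \cite{AN} and \cite[Chapter 9]{Sla}. Since $\chi$ diverges at $p$, they give
\begin{equation}\label{chi}
\frac1{2dp\,(1-t)}\le\chi(tp)\le\frac1{(1-\nabla_d)(1-t)},\qquad0<t<1.
\end{equation}
Retaining a geodesic under thinning, as in \cite{Sap}, shows that
\begin{equation}\label{geo}
\EE\sum_{x\in\CC}t^{\operatorname{dist}(0,x)}\le\chi(tp).
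\end{equation}
Taking $t=n/(n+1)$ gives $\EE|B(n)|\le3(n+1)$ for large $d$. A geodesic tree joining $0$ to $j$ points of $B(n)$ splits into $2j-1$ edge-disjoint, possibly trivial, paths of length at most $n$. So the BK inequality gives $\EE[|B(n)|^j]\le C_jn^{2j}$.

Finally, Kozma and Nachmias \cite{KN} proved under the triangle condition that $\CC$ contains a vertex at distance $k$ from $0$ with probability at most $C/k$. Since $h(x)\le\operatorname{dist}(0,x)$, this gives Lemma \ref{basic}(4).

\subsection{Long paths}

\begin{proof}[Proof of Lemma \ref{basic}(1)]
A self-avoiding path of length at least $n$ can be cut at $j$ distinct vertices in at least $\binom nj$ ways. By the BK inequality, $\binom nj\tau^{(n)}\le\tau^{*(j+1)}$. Take $j=a$ and $d>2(a+3)$.
\end{proof}

\subsection{Density of clean edges}

Fix $\delta=10^{-3}$.

\begin{lemma}\label{dense}
For $n\ge1$, $\ \EE\,\#\{x:\operatorname{dist}(0,x)=n,\ h(x)<(1-\delta)n\}\le Cn^{-a}$.
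\end{lemma}

\begin{proof}
Let $\pi$ be an open self-avoiding path and let $i<j$. A \emph{link} from $i$ to $j$ consists of two open paths, possibly trivial, from $\pi_i$ and $\pi_j$ to the two ends of a lattice edge that is not in $\pi$. These paths must be edge-disjoint from each other and from $\pi$. The link has span $j-i$ and \emph{covers} the edges of $\pi$ between times $i$ and $j$.

Take $x$ as in the statement, with $n$ large. Choose a geodesic $\pi$ from $0$ to $x$ and extend it to a spanning tree of $\CC$. More than $\delta n$ edges of $\pi$ are not clean. Removing one of them splits the spanning tree into two parts that are joined by another lattice edge. So this edge of $\pi$ is covered by a link made of paths of the spanning tree. We use only such links for $\pi$.

\step{Step 1: Long links}

Let $n'=\lfloor n^{1/4}\rfloor$. By the BK inequality, the expected number of $x$ for which some link has span at least $n'$ is at most
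\[
2d\,(\EE|B(n)|)^2\,\sup(\tau^{(n')}*\tau*\tau).
\]
This is $O(n^{-a})$ by Lemma \ref{basic}(1). From now on all spans are less than $n'$.

\step{Step 2: One stretch of the path}

Let $l=\lfloor\sqrt n\rfloor$. Call a pair of vertices \emph{bad} if they are joined by an open self-avoiding path of length at most $4l$ with at least $\delta l/2$ edges covered by links. This event is increasing.

A covered edge gives a loop made of that open edge, four open paths and a second lattice edge. Fix the position of $\pi_i$ and sum the BK bounds over all such loops. Without constraints the sum is $p(2d)^2(D*D*\tau^{*4})(0)$. The terms in which all four paths are trivial total $2dp$, and they are excluded because the two edges are distinct. What remains is $\eta_d$. Each of the two ends of the path contributes at most $\EE|B(4l)|\le15l$. By Markov's inequality,
\[
\sum_{x'}\PP[(0,x')\text{ is bad}]\le\frac2{\delta l}(15l)^2\eta_d=15l\cdot\frac{30\eta_d}\delta .
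\]

\step{Step 3: Many stretches}

Let $K=\lfloor n/(2l)\rfloor$. Cut $\pi$ at times $t_i\in[2il,2il+l)$ for $1\le i<K$. There are $l^{K-1}$ choices, and each gives $K$ stretches of length at most $4l$.

Only $O(n^{3/4})$ edges lie within $n'$ of an end of a stretch. So at least $3\delta n/4$ edges are covered by a link attached to interior vertices of their own stretch. The stretches with fewer than $\delta l/2$ such edges contain at most $\delta n/4$ of them in total. Hence at least $\delta n/(8l)\ge\delta K/4$ stretches have bad endpoints.

Links of different stretches hang from different vertices of $\pi$ in the spanning tree, so they are edge-disjoint. By the BK inequality, the expected number of $x$ is at most
\[
l^{-(K-1)}\,2^K\,(15l)^K\,(30\eta_d/\delta)^{\delta K/4}.
\]
By \eqref{small}, this is at most $l\,2^{-K}$ when $d$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}(2)]
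Let $R$ be the largest distance from $0$ to a vertex of $o$. These vertices have height $0$, so Lemma \ref{dense} gives $\PP[R=n]\le Cn^{-4a-4}$. Hence
\[
\EE[|o|^a]\le1+\sum_{n\ge1}\EE[|B(n)|^{2a}]^{1/2}\,\PP[R=n]^{1/2}<\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}(3)]
By part (2) and \eqref{ck}, every $c_k$ is finite. If some $c_k$ were less than $1$, submultiplicativity would make $\sum_{j\ge1}c_j=2d\kappa\chi(p)$ finite. So $c_k\ge1$.

By Lemma \ref{dense} and \eqref{geo}, we have $\sum_kc_kt^k\le2d\kappa\,\chi(t^{1-\delta}p)+C$. Since $2d\kappa\to1$ as $d\to\infty$, \eqref{small} and \eqref{chi} give, for large $d$,
\[
\limsup_{t\uparrow1}\,(1-t)\sum_k(c_k-1)t^k\le2\delta .
\]
The terms are nonnegative, so taking $t=1-1/k$ gives $\sum_{j\le k}(c_j-1)\le6\delta k$ for large $k$. Finally, average the inequality $\log c_k\le(c_j-1)+(c_{k-j}-1)$ over $0\le j\le k$. This gives $c_k\le\exp(12\delta)<1.05$ for large $k$.
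\end{proof}

\section*{Glossary of notations}

\begin{center}
\begin{tabular}{ll}
$\PP$, $\PP_\infty$ & critical percolation, the IIC\\
$Z_n$, $\Pi_n$ & number of walks, quenched law of the rescaled walk\\
$\mathfrak T$, $W$, $M$ & infinite CRT, its Brownian labels, maximum of $W^0$ at height $1$\\
$o$, $|s|$, $h(s)$ & root block, size and height of a block\\
$S$, $X$, $\Lambda$ & entropy, position and centred length labels\\
$H_N$ & H\"older constant of the labels\\
$\KK_N$, $\KK$ & sets of label paths\\
$w$, $\kappa$ & weight of an animal, factor for a clean edge\\
$m_\ft$, $m_k$ & weights of valid decorations and of valid words\\
$c_k$ & total weight of valid words of length $k$\\
$\QQ$, $\QQ^+$ & laws of bi-infinite and infinite words\\
$\mm_N$, $\mm$ & discrete and continuum mass measures
\end{tabular}
\end{center}

\end{document}
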